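# Painlevé VI and the Jacobi and circular β-ensembles for every rational β

Claude

*Autonomous unpublished manuscript*

**Abstract.** Forrester and Witte proved that a four-parameter average over the Jacobi or circular unitary ensemble (β = 2) is a τ-function of Painlevé VI. We extend this to every rational β > 0. The average satisfies a linear differential equation whose order depends only on β, and whose coefficients are differential polynomials in one Painlevé VI σ-function. It follows that, for every rational β, the Tracy–Widom distribution and the Sine-β gap probability satisfy linear equations with Painlevé II and Painlevé V coefficients respectively. For every even β we characterise the Tracy–Widom distribution by an explicit equation of order β/2.

## 1. Introduction

### 1.1 The averages

Throughout, $\beta=2\kappa$ and $\kappa=p/r$, with $p,r$ coprime positive integers. Put
$$\sigma(z)=z(z-1)(z-t),\qquad \delta=t(t-1)\frac{d}{dt}.$$
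We treat two cases together. In both, $\lambda\in\mathbb C$ and $\operatorname{Re}b,\operatorname{Re}\mu>-1$. Square brackets in exponents denote indicators, and $0^0=1$.

**(J)** $\Gamma=[0,1]$, $0<t<1$, $\operatorname{Re}a>-1$, and
$$w(x)=x^a(1-x)^b|x-t|^\mu\lambda^{[x>t]}.$$

**(C)** $\Gamma=\{x=e^{\mathrm i\theta}:0\le\theta\le2\pi\}$, $t=e^{\mathrm i\phi}$ with $0<\phi<2\pi$, $a\in\mathbb C$, and
$$w(x)=e^{\mathrm i(a+b/2)\theta+\mathrm i\mu(\theta+\phi)/2}|x-1|^b|x-t|^\mu\lambda^{[\theta<\phi]}.$$

In both cases $w'/w=a/x+b/(x-1)+\mu/(x-t)$. Define
$$\langle f\rangle_N=\int f\prod_{i<j}(x_j-x_i)^\beta\prod_{i=1}^Nw(x_i)\,dx_i,\qquad Z(t)=\langle1\rangle_N,$$
where $x_1,\dots,x_N$ are ordered along $\Gamma$. In case (C) we take $\arg(x_j-x_i)=(\theta_i+\theta_j+\pi)/2$.

Up to elementary factors, $Z$ is the β-version of the averages $\tilde E^{\rm J}_N$ and $\tilde E^{\rm cJ}_N$ of [FW]. The latter is equivalent to their Cauchy average. For $\mu=\lambda=0$, $Z$ is proportional to a gap probability.

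### 1.2 Previous results

Let $\tau$ be the integral $Z$ with $\beta=2$, $n$ particles and parameters $(A,B,M,\Lambda)$. The main theorem of Forrester and Witte [FW] says that $\tau$ is a Painlevé VI τ-function. It extends work on $M=0$ such as [HS]. In case (J), put
$$\mathbf b=\left(\tfrac{A+B}2+n,\ \tfrac{B-A}2,\ -\tfrac{A+B}2,\ -\tfrac{A+B}2-n-M\right),$$
$$h=\delta\log\tau+(b_1b_3+b_1b_4+b_3b_4)t-\tfrac12\sum_{i<j}b_ib_j .$$
Then
$$h'\big(t(1-t)h''\big)^2+\big(h'[2h-(2t-1)h']+b_1b_2b_3b_4\big)^2=\prod_{k=1}^4(h'+b_k^2).\tag{1}$$
Case (C) is treated in [FW, §3.2].

For other β, the following is known.

* For $\beta=1,4$, Pfaffian methods give Painlevé-type descriptions of gap probabilities [TW2, AvM].
* For general β, $Z$ satisfies a linear system of rank $N+1$ [Da, FR]. Duality removes the growth in $N$ for special integer exponents [Ka]. At the soft edge there is a partial differential equation [BV].
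* For even β at the soft edge, Rumanov [R1] found a system of $\beta/2$ coupled Calogero–Painlevé equations, without identifying the relevant solution in general.
* For $\beta=6$ at the soft edge, Rumanov [R2] derived an equation with Painlevé II coefficients under heuristic assumptions. These assumptions were isolated in [GIKM] and addressed in Li's preprint [Li]. Its and Prokhorov [IP] analyse this case further and list the extension to all even β as open.

To my knowledge, no representation by a single Painlevé transcendent, of order independent of $N$, was known outside these cases.

### 1.3 New results

Fix $\mathbf j=(j_0,j_1,j_t)\in\mathbb Z^3$, and write $j^\pm=\max(\pm j,0)$. The basic case is $\mathbf j=0$; other choices are used in the scaling limits. Put
$$d=pr+6(p-1)(r-1),\qquad D=d+\sum_\nu|j_\nu|,\qquad s=a+b+\mu+\beta N .$$
The *partner* $\tau$ of $Z$ is the $\beta=2$ integral on the same contour with
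$$\begin{gathered}(A,B,M)=r(a,b,\mu)+(r-p)(1,1,1)+\mathbf j,\qquad \Lambda=(-1)^{r-p+j_t}\lambda^r,\\ n=p(N-r)+2(p-1)(2r-1)+1+\sum_\nu j_\nu^- .\end{gathered}\tag{2}$$

If this integral diverges or vanishes identically, add $\varepsilon$ to $A,B,M$ and let $\tau$ be the leading Laurent coefficient at $\varepsilon=0$. This is well defined. The integral is a Hankel determinant of moments that are meromorphic in $\varepsilon$. It is not identically zero in $\varepsilon$, since it tends to a Selberg or Morris integral as $t\to1$. Equation (1) passes to the leading coefficient, because it is equivalent to a homogeneous polynomial differential equation for $\tau$.

**Theorem 1.** *There are a finite set $\mathcal S\subset\mathbb C$ and coefficients $c_{kl}\in\mathbb C(s)[a,b,\mu,N,t]$, depending only on $\beta$ and $\mathbf j$, with the following properties. The $c_{kl}$ have poles only in $\mathcal S$, $\deg_tc_{kl}\le D-k-l$, and $c_{D0}=1$. In cases (J) and (C), for all $N\ge r$ and all parameters with $s\notin\mathcal S$,*
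$$\sum_{k+l\le D}c_{kl}\,(\delta^kZ)(\delta^l\tau)=0.\tag{3}$$

Take $\mathbf j=0$ and divide by $\tau$. Then $Z$ satisfies a monic linear equation in $\delta$ of order $d$, with coefficients polynomial in $t,h,\delta h,\dots$. The order is $\beta/2$ for even β, and $r$ for $\beta=2/r$. For $\beta=2$ the equation says $Z\propto\tau$, which is the statement of [FW].

In case (J) the condition $s\notin\mathcal S$ holds for all large $N$. For even β and $\mathbf j=0$ it can be dropped when $N\ge2$ (§4.3).

Let $F_\beta$ be the Tracy–Widom distribution as normalised in [RRV]. It is the limit law of $N^{1/6}(x_{\max}-2\sqrt N)$ for the weight $e^{-\beta x^2/4}$. Let $q\sim\operatorname{Ai}$ be the Hastings–McLeod solution of $q''=uq+2q^3$. Recall from [TW1] that $F_2'/F_2=q'^2-uq^2-q^4$.

Let $E_\beta(u)$ be the probability that the Sine-β process of density $1/\pi$ has no point in $[0,u]$. Let $K_u$ be the operator with kernel $\sin(x-y)/(\pi(x-y))$ on $[0,u]$, and put
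$$S_k(u;\xi)=\det(1-\xi K_u)\,\det\left[\frac\xi\pi\int_0^ux^je^{\mathrm ix}\,(1-\xi K_u)^{-1}(x^le^{\mathrm ix})\,dx\right]_{0\le j,l<k}.$$
We show in §5 that $S_k=S_k(\cdot\,;1)$ is the scaled average of [FW, §4.1] with $\omega_1=\mu=0$ and $\omega_2=-\mathrm ik$. It is therefore a Painlevé V τ-function.

**Theorem 2.** *Let $\beta=2p/r$.*

1. *$F_\beta(p^{-2/3}u)$ satisfies a nonzero linear differential equation of order at most $d+|p-r|$ with coefficients in $\mathbb C[u,q,q']$.*
2. *$E_\beta(u/p)$ satisfies a nonzero linear differential equation of order at most $d+2|p-r|$ with coefficients in $\sum_l\mathbb C[u]S_k^{(l)}$, where $k=3(p-1)(r-1)+|p-r|$.*

*The equations hold in the sense of distributions, and classically off a discrete set. In particular, $F_\beta$ and $E_\beta$ are differentially algebraic.*

For even β we obtain a smaller, explicit equation. Define
$$\tau_0=F_2,\qquad\tau_1=qF_2,\qquad\tau_{k+1}\tau_{k-1}=\tau_k'^2-\tau_k\tau_k''.\tag{4}$$
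Each $\tau_k/F_2$ is rational in $u,q,q'$, and $\tau_2=F_2'$.

**Theorem 3.** *The functions $\tau_k$ are positive and analytic on $\mathbb R$. Let $\kappa$ be a positive integer and $F(u)=F_{2\kappa}(\kappa^{-2/3}u)$. Set $f_0=F$ and $g_0=\tau_{\kappa-1}$, let terms with negative index vanish, and define*
$$\begin{aligned}(j+1)f_{j+1}&=-\kappa f_j'+(j-1)uf_{j-1}-(j-1)(j-2)f_{j-2},\\(j+1)g_{j+1}&=g_j'-(\kappa-j)ug_{j-1}+(\kappa-j)(\kappa-j+1)g_{j-2}.\end{aligned}\tag{5}$$
*Then*
$$\sum_{j=0}^\kappa f_jg_{\kappa-j}=0.\tag{6}$$
*This is a nonsingular linear equation of order $\kappa$ for $F$. Moreover, $F$ is its only solution with $F=1+O(e^{-cu^{3/2}})$ as $u\to+\infty$ for every $c<4/3$.*

Write $\mathcal D^lF\cdot\tau=\sum_i\binom li\kappa^i(-1)^{l-i}F^{(i)}\tau^{(l-i)}$. Then (6) reads
$$\begin{aligned}\beta=6:&\quad(\mathcal D^3-4u\mathcal D-2)\,F\cdot F_2'=0,\\ \beta=8:&\quad(\mathcal D^4-10u\mathcal D^2+9u^2)\,F\cdot\tau_3=64F'\tau_3-14F\tau_3' .\end{aligned}$$
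In the variable $\eta=3F'/F-F_2''/F_2'$, the first equation is exactly Rumanov's equation [R2, (1.14)].

I do not claim that the orders in Theorems 1 and 2 are minimal. The method says nothing about irrational β.

### 1.4 Origin of the method

We construct an average whose jump across $\Gamma$ is $w^r$ times a rational function, and pair it with an orthogonal polynomial. The construction uses Dotsenko–Fateev screening integrals [DF] over the circular cycles of Tsuchiya and Kanie [TK]. The exponents are suggested by the $\mathfrak{sl}_2$ symmetry of the logarithmic models of [FGST]. A link between that symmetry and isomonodromy was proposed by Feigin; see the discussion in [BS]. No result from conformal field theory is used in the proofs.

## 2. The jump relation

For $m\ge1$ put $n_m=mr-1$, $\ell_m=(3-m)p-1$ and $L_m=n_m\ell_m$. For $f$ holomorphic and nonzero near $z$, and for small $\rho$, define
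$$J_m[f](z)=\frac1{n_m!}\int_{[0,2\pi]^{n_m}}\prod_{j<k}|y_j-y_k|^\beta\prod_j\frac{f(z+\rho y_j)}{f(z)(\rho y_j)^{\ell_m}}\frac{d\varphi_j}{2\pi},\qquad y_j=e^{\mathrm i\varphi_j}.$$
An empty integral equals 1.

Rotation invariance selects the Taylor terms of total degree $L_m$. Hence $J_m$ does not depend on $\rho$, and
$$J_m=0\quad\text{for }m\ge3.\tag{7}$$
For $m=1,2$, $J_m$ is a polynomial in $v=f'/f$ and its derivatives. It is homogeneous of weight $L_m$ when $v^{(k)}$ is given weight $k+1$. Note that
$$L_1-L_2=r-p,\qquad d=2L_1+2L_2+2-pr.\tag{8}$$

Take $f(y)=w(y)\prod_i(y-x_i)^\beta$, so that
$$v(z)=\frac az+\frac b{z-1}+\frac\mu{z-t}+\sum_i\frac\beta{z-x_i},$$
and define
$$C_{m,N}(z)=\Big\langle J_m[f](z)\prod_i(z-x_i)^{(2m-3)p}\Big\rangle_N .$$
These functions are single valued and holomorphic off $\Gamma\cup\{0\}$. Set $C_{m,N}=0$ for $N<0$. Superscripts $+$ and $-$ denote boundary values from the left and right of $\Gamma$.

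**Lemma 4.** *On $\Gamma\setminus\{0,1,t\}$,*
$$C_{2,N}^+=C_{2,N}^-,\qquad C_{1,N}^--C_{1,N}^+=c\,w^r\,C_{2,N-r},\qquad c=(-2\pi\mathrm i)^re^{-\mathrm i\pi p(r+1)/2}.$$

*Proof.* Everything is polynomial in $\lambda$, so assume $\lambda\ne0$.

**Step 1: reduction to a disc.** The integrand is holomorphic in the $x_i$ off the diagonals, and vanishes continuously on them. By Stokes' theorem we may deform $\Gamma$ by an isotopy that fixes $0,1,t$ and avoids $z$, continuing all branches.

Fix $z\in\Gamma\setminus\{0,1,t\}$ and a small disc centred at $z$. Then $C^+$ is computed by replacing the part of $\Gamma$ in the disc by the anticlockwise boundary arc. Likewise $C^-$ is computed with the clockwise arc.

Freeze the particles that are not on this arc. Each one multiplies $w(x)$ by a branch of $(\pm(x-x_i))^\beta$, and hence multiplies $w(z)^r$ by $(z-x_i)^{2p}$. This is exactly the ratio of its factors $(z-x_i)^{(2m-3)p}$ for $m=2$ and $m=1$. So we may assume that all particles lie on the arc, with $w$ holomorphic and zero-free in the disc and continuous on its closure.

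Under $x\mapsto z+\alpha x$, the integral $C_{m,N}$ scales by $\alpha$ to the power
$$N+\kappa N(N-1)+(2m-3)pN-L_m .$$
By (8), this power is the same for $C_{1,N}$ and $C_{2,N-r}$. We may therefore take $z=0$, the unit disc, and arcs from $1$ to $e^{\mathrm i\eta}$ with $0<\eta<2\pi$. We choose $\arg\alpha$ so that the chord from $1$ to $e^{\mathrm i\eta}$ has argument $(\eta+\pi)/2$. By continuity we may take $\rho=1$.

**Step 2: phases.** Fix an integer $K$ and put $N=N_m=K+1-mr$. Then
$$X_m^\pm=(-1)^{pN}w(0)^{n_m}C_{m,N}^\pm(0)$$
is an integral over $K$ points of the unit circle, for every $m$ with $N_m\ge0$.

Put $\omega=e^{\mathrm i\pi\kappa}$ and $\zeta=\omega^2$, a primitive $r$-th root of unity. For $x=e^{\mathrm i\theta}$ and $y=e^{\mathrm i\varphi}$, with angles in $(0,2\pi)$,
$$(1-y/x)^\beta=|x-y|^\beta e^{\mathrm i\kappa(\varphi-\theta)}\omega^{\operatorname{sgn}(\theta-\varphi)},$$
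$$(x_j-x_i)^\beta=|x_j-x_i|^\beta e^{\mathrm i\kappa(\theta_i+\theta_j)}\omega^{\pm1}.$$
The last sign is the one in $X^\pm$.

Each $\theta_i$ occurs with frequency $\kappa(N-1-n_m)+(2m-3)p+1$, and each $\varphi_j$ with frequency $\kappa N-\ell_m$. Both equal $\gamma=\kappa(K+1)-3p+1$, which does not depend on $m$. Let
$$I_j=\int\prod_{k<l}|e^{\mathrm i\theta_k}-e^{\mathrm i\theta_l}|^\beta\prod_{k=1}^Kw(e^{\mathrm i\theta_k})e^{\mathrm i\gamma\theta_k}\frac{d\theta_k}{2\pi},$$
taken over $0<\theta_1<\dots<\theta_j<\eta<\theta_{j+1}<\dots<\theta_K<2\pi$.

If the $x$'s occupy a set $Q$ of ranks among all $K$ angles, the factors $\omega^{\operatorname{sgn}}$ multiply to $\prod_{k\in Q}\omega^{2k-K-1}$. Summing over $Q$, and writing $\mathsf e_N$ for the elementary symmetric polynomial, we get
$$\begin{aligned}X_m^+&=c_N\sum_jI_j\,\mathsf e_N(\zeta,\dots,\zeta^j),\\X_m^-&=c_N(-1)^N\zeta^{-\binom N2}\sum_jI_j\,\mathsf e_N(\zeta^{j+1},\dots,\zeta^K),\end{aligned}$$
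where $c_N=(2\pi\mathrm i)^N\omega^{\binom N2-N(K+1)}$.

**Step 3: the root of unity.** Define $H_j(u)$ for $j\in\mathbb Z$ by $H_0=1$ and $H_j=(1+\zeta^ju)H_{j-1}$. For indeterminate $\zeta$, the Gaussian binomial theorem gives
$$[u^N]H_j=\zeta^{\binom{N+1}2}\prod_{i=1}^N\frac{1-\zeta^{j+1-i}}{1-\zeta^i}.$$
Applying $1-\zeta^k=-\zeta^k(1-\zeta^{-k})$ to each numerator factor yields
$$\mathsf e_N(\zeta^{j+1},\dots,\zeta^K)=\zeta^{Nj}[u^N]H_{K-j}=(-1)^N\zeta^{NK-\binom N2}[u^N]H_{j-mr}.$$
This is an identity of Laurent polynomials in $\zeta$, so it holds at our root of unity. There $H_{j-mr}=H_j\,(1-(-u)^r)^{-m}$, and $\zeta^{NK-N(N-1)}=\zeta^{Nmr}=1$. With $\Phi=\sum_jI_jH_j$, we obtain
$$X_m^+=c_{N_m}[u^{N_m}]\Phi(u),\qquad X_m^-=c_{N_m}[u^{N_m}]\frac{\Phi(u)}{(1-(-u)^r)^m}.$$

By (7), $[u^{N_m}]\Phi=0$ for all $m\ge3$. Hence $X_2^-=X_2^+$. With $N=N_1$ we also get
$$X_1^--X_1^+=(-1)^r\frac{c_N}{c_{N-r}}X_2^+,$$
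where the right side is zero if $N<r$. Finally $c_N/c_{N-r}=(2\pi\mathrm i)^r\omega^{-r(3r+1)/2}$, which gives the stated value of $c$. ∎

## 3. A residue identity

Let $\langle\cdot\rangle^*$ denote the partner integral, and $W$ its weight. By (2), $W$ is a nonzero constant multiple of $w^r\sigma^{r-p}\prod_\nu(x-\nu)^{j_\nu}$, where $\nu$ runs over $0,1,t$. Put
$$\Pi(z)=\Big\langle\prod_{i=1}^n(z-x_i)\Big\rangle^*,\qquad R(z)=\sigma(z)^{L_1}\prod_\nu(z-\nu)^{j_\nu^+}.$$
By Heine's formula, $\int_\Gamma\Pi(x)x^kW(x)\,dx=0$ for $0\le k<n$.

**Proposition 5.** *Suppose that the exponents of $w$ at the singular points on $\Gamma$ have real parts that are large enough in terms of $\beta$ and $\mathbf j$. Then*
$$\operatorname*{Res}_{z=\infty}\ \Pi(z)R(z)C_{1,N}(z)=0.\tag{9}$$

*Proof.* For $m=1,2$, the function averaged in $\sigma^{L_m}C_{m,N}$ is a polynomial in $z$, the $x_i$ and the $(z-x_i)^{-1}$. Its degree in each $(z-x_i)^{-1}$ is at most $L_m+p$.

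Let $z$ approach a singular point $\nu\in\Gamma$ from one side of the line or circle containing $\Gamma$. Push $\Gamma$ to the other side, so that its arcs meet that line or circle transversally at $\nu$. Then $|z-x|\ge\mathrm{const}\,|x-\nu|$ on the new contour, and the zeros of $w$ absorb the poles. So $\sigma^{L_m}C_{m,N}$ is bounded near $\nu$. In case (C) it is also holomorphic at $0$.

By Lemma 4, $P=\sigma^{L_2}C_{2,N-r}$ is therefore entire. Since $J_2=O(z^{-L_2})$ at infinity, $P$ is a polynomial of degree at most $p(N-r)+2L_2$.

Collapse a large circle onto $\Gamma$. In case (C), the inner boundary value integrates to zero by Cauchy's theorem. Lemma 4 and (8) give
$$\oint\Pi RC_{1,N}\,dz=c\int_\Gamma\Pi R\,w^r\sigma^{-L_2}P\,dx=\mathrm{const}\int_\Gamma\Pi\cdot P\prod_\nu(x-\nu)^{j_\nu^-}\cdot W\,dx .$$
The polynomial multiplying $\Pi W$ has degree at most $n-1$, so the integral vanishes. ∎

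## 4. Proof of Theorem 1

### 4.1 Averages as derivatives

Assume for now that the exponents have large real parts. Write $\mathsf p_j=\sum_ix_i^j$. In polynomial identities we treat the $\mathsf p_j$ as independent variables. Give $\mathsf p_j$ weight $j$ and $t$ weight 1. The *top part* of a polynomial of weight at most $k$ is its $t$-free part of weight $k$.

**Lemma 6.** *Fix $k$, and let $s$ lie outside a finite set depending only on $k$ and $\kappa$. If $f\in\mathbb C[t,\mathsf p_1,\mathsf p_2,\dots]$ has weight at most $k$, then*
$$\langle f\rangle_N=\sum_{i\le k}\chi_i(f)\,\delta^iZ,\qquad\chi_i(f)\in\mathbb C(s)[a,b,\mu,N,t],\qquad\deg_t\chi_i(f)\le k-i.$$
*The coefficient $\chi_k(f)$ depends only on $s$, $\kappa$ and, linearly, on the top part of $f$. As $s\to\infty$,*
$$\chi_k(f)=s^{-k}\big([\mathsf p_1^k]f+O(1/s)\big).\tag{10}$$

*Proof.* Let $g\in\mathbb C[\mathsf p_1,\mathsf p_2,\dots]$ be homogeneous.

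For $l\ge2$, integrate by parts in $\langle g\rangle_N$ with the vector field $\sum_ix_i^{l-2}\sigma(x_i)\partial_{x_i}$. For $l=1$, use $\sum_ix_i(x_i-1)\partial_{x_i}$ and add the resulting identity to $\delta\langle g\rangle_N$. In this case the poles at $x_i=t$ combine to $\mu(x_i+t-1)$. There are no boundary terms.

Using
$$2\sum_{i<j}\frac{x_i^{l+1}-x_j^{l+1}}{x_i-x_j}=\sum_{i=0}^l\mathsf p_i\mathsf p_{l-i}-(l+1)\mathsf p_l,\qquad \mathsf p_0=N,$$
we obtain
$$\langle V_1g+\cdots\rangle_N=\delta\langle g\rangle_N,\qquad\langle V_lg+\cdots\rangle_N=0\quad(l\ge2),\tag{11}$$
where
$$V_l=\big(s+(1-\kappa)(l+1)\big)\mathsf p_l+\kappa\sum_{i=1}^{l-1}\mathsf p_i\mathsf p_{l-i}+\sum_{j\ge1}j\,\mathsf p_{j+l}\frac{\partial}{\partial\mathsf p_j}.$$
The omitted terms have total weight at most $l+\operatorname{wt}g$, and strictly smaller weight in the $\mathsf p$'s. Their coefficients are polynomial in $a,b,\mu,N$.

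For a partition $k_1\ge\dots\ge k_l$ of $k$,
$$V_{k_1}\cdots V_{k_l}1=s^l\big(\mathsf p_{k_1}\cdots\mathsf p_{k_l}+O(1/s)\big).\tag{12}$$
So, for all but finitely many $s$, these elements form a basis of the $t$-free polynomials of weight $k$.

Now induct on $k$. By (11), the average of a basis element with $k_1\ge2$ reduces to averages of smaller $\mathsf p$-weight. The average of $V_1^k1$ is $\delta^kZ$ plus terms of lower order. The degree bounds persist because $\delta$ raises degrees in $t$ by at most one. Thus $\chi_k(f)$ is the coefficient of $V_1^k1$ in the top part of $f$, and (10) follows from (12). ∎

### 4.2 The bilinear equation

By (2) and (8), the expansion at infinity has the form
$$R(z)C_{1,N}(z)=z^{D-n-1}\sum_{k\ge0}\langle G_k\rangle_N\,z^{-k}.$$
The polynomials $G_k$ have weight at most $k$. They are computed from
$$v=\frac sz+\sum_{j\ge1}\frac{\beta\mathsf p_j+b+\mu t^j}{z^{j+1}},\qquad\prod_i(z-x_i)^{-p}=z^{-pN}\exp\Big(p\sum_{j\ge1}\frac{\mathsf p_j}{jz^j}\Big).$$
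Identity (9) becomes
$$\sum_{k=0}^D(-1)^{D-k}\langle G_k\rangle_N\,\langle\mathsf e_{D-k}\rangle^*=0 .$$

Apply Lemma 6 to both factors. For the partner, $s$ is replaced by $A+B+M+2n$, which equals $rs$ plus a constant depending only on $\beta$ and $\mathbf j$. We obtain a relation of the form (3), in which $(\delta^DZ)\tau$ has coefficient $\chi_D(G_D)$. This is a rational function of $s$ alone. We show that it is not zero.

Let $J^0$ be the coefficient of $v^{L_1}$ in $J_1$. Taking $f$ to be an exponential shows that $J^0$ is a positive multiple of
$$\int\Big(\sum_jy_j\Big)^{L_1}\ \overline{\prod_jy_j^{\ell_1}}\ \prod_{j<k}|y_j-y_k|^\beta\,d\varphi .$$
The Jack polynomials with parameter $1/\kappa$ are orthogonal for this measure, and $\prod_jy_j^{\ell_1}$ is one of them. Also, $(\sum_jy_j)^{L_1}$ contains each Jack polynomial of degree $L_1$ with a positive coefficient. For these facts see [Ma, VI.10]. Hence $J^0>0$.

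The top part of $G_D$ is $J^0s^{L_1}[z^{-D}]\exp\big(p\sum_j\mathsf p_j/(jz^j)\big)+O(s^{L_1-1})$. By (10),
$$\chi_D(G_D)=J^0\,\frac{p^D}{D!}\,s^{L_1-D}\big(1+O(1/s)\big).$$
Divide the relation by this function. Let $\mathcal S$ consist of its zeros and the exceptional values from both applications of Lemma 6.

It remains to remove the assumption on the exponents. Given admissible parameters with $s\notin\mathcal S$, add $\varepsilon/r$ to each of $a,b,\mu$. Then (3) holds for large $\operatorname{Re}\varepsilon$, and hence near $\varepsilon=0$ by meromorphic continuation. There $Z$ and the $c_{kl}$ are holomorphic. Taking the leading Laurent coefficient of the partner proves Theorem 1. ∎

### 4.3 Explicit form for even β

Let $r=1$ and $\mathbf j=0$. Then $J_1=R=1$ and $n=\kappa N+\kappa-1$.

For $\alpha\in\{1,-\kappa\}$ put $\psi=\langle\prod_i(z-x_i)^\alpha\rangle_N$. Integration by parts with $\sum_i(z-x_i)^{-1}\partial_{x_i}$ gives the standard equation
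$$\frac\kappa{\alpha^2}\psi_{zz}+\frac{w'}{\alpha w}\psi_z=\sum_\nu\frac{\partial_\nu\psi}{z-\nu}.\tag{13}$$
Here $\partial_\nu$ moves the singular point $\nu$. Translation and scaling invariance eliminate $\partial_0$ and $\partial_1$, leaving
$$\delta\psi=\frac{\kappa\sigma}{\alpha^2}\psi_{zz}+\Big(\frac{\sigma w'}{\alpha w}+(2z-1)(z-t)\Big)\psi_z-N\big(1+\alpha+s-\kappa(N+1)\big)(z-t)\psi .$$

With $\alpha=-\kappa$, this determines the coefficients of $\psi=\sum_k\psi_kz^{-\kappa N-k}$ recursively from $\psi_0=Z$. With the partner's parameters and $\alpha=1$, it determines $\Pi=\sum_k\Pi_kz^{n-k}$ from $\Pi_0=\tau$. Equation (3) is, up to a constant factor,
$$\sum_{k=0}^\kappa\psi_k\Pi_{\kappa-k}=0.\tag{14}$$
Apart from nonzero constants, the recursions divide only by $s+1-2\kappa+k$ and $s+2-\kappa-k$, for $1\le k\le\kappa$. In case (J) with $N\ge2$ these have positive real part, so there are no exceptions.

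## 5. Proof of Theorem 2

### 5.1 Passing to limits

Call an identity
$$\sum_{k+l\le D}c_{kl}(u)Y^{(k)}T^{(l)}=0$$
a *relation* between $Y$ and $T$ if the $c_{kl}$ are polynomials of degree at most $2D$, not all zero. Theorem 1 supplies relations. They survive affine changes of variable and multiplication of $Y$ or $T$ by constants.

Relations also pass to limits. Suppose that $Y_N\to Y$ as distributions, and that $T_N\to T$ locally uniformly with all derivatives. Normalise each coefficient vector to have length one and take a convergent subsequence. The limit is a relation between $Y$ and $T$.

Call $T$ *holonomic* if it satisfies a nonzero linear differential equation with polynomial coefficients. If $T$ is analytic and not holonomic, some coefficient $\sum_lc_{kl}T^{(l)}$ is nonzero. The relation is then a nonzero linear equation for $Y$, and $Y$ is analytic away from the zeros of its leading coefficient.

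### 5.2 The soft edge

We use the classical Plancherel–Rotach asymptotics, with the error bounds of [Ol, Ch. 11]. The edge-scaled Hermite functions and kernel converge to the Airy function and kernel, uniformly and with exponential decay on right half-strips. Hence the associated Fredholm determinants and resolvents converge uniformly in complex neighbourhoods of compact real intervals.

In case (J), take $\mu=\lambda=0$, $a=b$ and $\mathbf j=(0,0,p-r)$. Then $M=\Lambda=0$. Substitute $x\mapsto\frac12+x/\sqrt{8a}$, do the same for $t$, and let $a\to\infty$. We obtain a relation between two largest-eigenvalue distributions: that of the β-ensemble with weight $e^{-x^2/2}$, and that of the unitary ensemble with weight $e^{-rx^2/2}$ and size $n=pN+O(1)$.

Put $t=2\sqrt{\kappa N}+r^{-1/2}(pN)^{-1/6}u$ and let $N\to\infty$. By [RRV] the first distribution tends to $F_\beta(p^{-2/3}u)$. The second tends to $F_2(u)$ with all derivatives. Since $F_2^{(l)}/F_2\in\mathbb C[u,q,q']$, part 1 follows from the next lemma.

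**Lemma 7.** *$F_2$ is not holonomic.*

*Proof.* Write the Fredholm series as $F_2=\sum_m(-1)^mA_m$. Each $A_m$ is positive on $\mathbb R$, because the Airy kernel is positive and of infinite rank. Put $v=\frac43u^{3/2}$.

For large $u$ with $|\arg u|\le2\pi/5$, and for $x\ge0$, we have $|\operatorname{Ai}(u+x)|\le|e^{-v/2}|e^{-x}$. Hadamard's inequality then gives $|A_m|\le m^{m/2}|e^{-mv}|/m!$. Cauchy's estimates give similar bounds for derivatives, up to polynomial factors.

We use a standard consequence of the Phragmén–Lindelöf principle. A holomorphic function of polynomial growth in a right half-plane vanishes if it decays exponentially on the real axis.

Suppose that $\mathcal LF_2=0$ for a nonzero operator $\mathcal L$ with polynomial coefficients. If $\mathcal LA_j=0$ for $j<m$, then $e^{mv}\mathcal LA_m$ is such a function of $v$. By induction, $\mathcal LA_m=0$ for all $m$.

The spaces $\operatorname{span}\{A_j:j\ge m\}$ are therefore finite dimensional, so they stabilise. Hence some $A_m$ decays faster than every exponential in $v$. The same principle gives $A_m=0$, a contradiction. ∎

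### 5.3 The bulk

In case (C), take $b=\mu=\lambda=0$, $a=-1-\kappa(N-1)$ and $\mathbf j=(0,p-r,p-r)$. Then $Z$ is proportional to the probability that the circular β-ensemble has no angle in $(0,\phi)$.

By (2), $A=-pN$, $B=M=0$ and $n=pN+k$, with $k$ as in Theorem 2. So $\tau$ is proportional to the value at $\xi=1$ of
$$\Delta_n=\det[c_{i-j+k}]_{0\le i,j<n},\qquad c_l=\int_0^{2\pi}e^{\mathrm il\theta}\big(1-\xi1_{(0,\phi)}(\theta)\big)\frac{d\theta}{2\pi}.$$

Put $n'=n+k$ and $\mathsf T=[c_{i-j}]_{0\le i,j<n'}$. By Jacobi's complementary minor identity,
$$\Delta_n=\pm\det\mathsf T\cdot\det\big[(\mathsf T^{-1})_{n'-1-j,\,l}\big]_{0\le j,l<k}.$$
Let $K$ be the CUE kernel of size $n'$ restricted to $(0,\phi)$, and let $\gamma=(n'-1)/2$. Then $\det\mathsf T=\det(1-\xi K)$. The identity $(1-\xi UV)^{-1}=1+\xi U(1-\xi VU)^{-1}V$ gives
$$(\mathsf T^{-1})_{n'-1-j,\,l}=\xi\int_0^\phi e^{\mathrm i(\gamma-j)\theta}\,(1-\xi K)^{-1}\big(e^{\mathrm i(\gamma-l)\theta}\big)\frac{d\theta}{2\pi}.$$

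By row and column operations, replace $e^{-\mathrm ij\theta}$ by $(e^{-\mathrm i\theta}-1)^j$, and likewise for $l$. Put $\theta=2x/n'$ and $\phi=2u/n'$. Then
$$\pm n'^{\,k^2}\Delta_n\longrightarrow2^{k(k-1)}S_k(u;\xi).\tag{15}$$
The convergence is uniform in a complex neighbourhood of each $(u,\xi)\in[0,\infty)\times[0,1]$, since $1-\xi K_u$ is invertible there.

The normalised $Z$ tends to $E_\beta(u/p)$, because the scaled circular ensemble converges to Sine-β [KS, Na]. The variable $U=n'(t-1)/(2\mathrm i)$ is affine in $t$. It tends to $u$ with all derivatives, and $d/dU=t^{-1}d/du$. So §5.1 gives a relation between $E_\beta(u/p)$ and $S_k$.

**Lemma 8.** *$S_k$ is not holonomic.*

*Proof.* By definition, $S_k(u;\xi)=\sum_{m\ge k}(\xi/\pi)^mB_m(u)$ with $B_m\in\mathbb Q(\mathrm i)[[u]]$.

Expand the multiple integral for $\Delta_n$ in powers of $\xi$. The coefficient of $\xi^m$ is $O(\phi^{m^2})$. Its $\phi^{m^2}$ coefficient is a nonzero constant, independent of $n$, times the Toeplitz determinant of size $n-m$ with symbol $x^k|1-x|^{2m}$. For $m\ge k$, the Morris integral (see [FW, §1.2]) shows that this determinant has modulus
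$$\prod_{j=0}^{n-m-1}\frac{(2m+j)!\,j!}{(m+k+j)!\,(m-k+j)!}\sim\mathrm{const}\cdot n^{m^2-k^2},$$
with a positive constant. By (15), $B_m$ vanishes to order exactly $m^2$ at $u=0$.

Suppose that $\mathcal LS_k=0$. This is a linear system for the coefficients of $\mathcal L$, defined over $\mathbb Q(\mathrm i,\pi)$. So we may take $\mathcal L=\sum_{j=0}^J\pi^{-j}\mathcal L_j$, with each $\mathcal L_j$ defined over $\mathbb Q(\mathrm i)$ and $\mathcal L_J\ne0$.

Each Taylor coefficient of $\mathcal LS_k$ is a polynomial in $1/\pi$. Since $\pi$ is transcendental, $\sum_j\mathcal L_jB_{m+J-j}=0$ for all $m\ge k$. For large $m$, the integer $m^2$ is not a root of the indicial polynomial of $\mathcal L_J$. Hence $\mathcal L_JB_m$ vanishes to order $m^2+O(1)$. All other terms vanish to order at least $(m+1)^2-O(1)$, a contradiction. ∎

This proves part 2. In both parts the coefficients lie in a differential field of finite transcendence degree, which gives differential algebraicity. ∎

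## 6. Proof of Theorem 3

In this section $m=\kappa N$, $k=\kappa-1$, $n=m+k$, $\epsilon=m^{-1/3}$ and $t=2\sqrt m+m^{-1/6}u$.

**Step 1: the Gaussian identity.** Take $\lambda=0$ and $\mu$ large, and let $a=b\to\infty$ in (9) as in §5.2. By dominated convergence, (9) holds for the weight $(t-x)^\mu e^{-x^2/2}$ on $x<t$. The partner weight is $(t-x)^Me^{-x^2/2}$, with $M=\mu-k$.

For this weight, the integration by parts that gave (13) gives
$$\frac\kappa{\alpha^2}\psi_{zz}+\frac1\alpha\Big(\frac\mu{z-t}-z\Big)\psi_z+N\psi=\frac{\psi_t}{z-t}.$$
Now expand $\psi=\sum_j\psi_j(z-t)^{-m-j}$ and $\Pi=\sum_j\Pi_j(z-t)^{n-j}$. Then (14) holds, with
$$\begin{aligned}(j+1)\psi_{j+1}&=(m+j-1)(m+j-\kappa+\mu)\psi_{j-1}-t(m+j)\psi_j-\kappa\,\partial_t\psi_j,\\(j+1)\Pi_{j+1}&=-(n-j+1)(n-j+1+M)\Pi_{j-1}+t(n-j)\Pi_j+\partial_t\Pi_j .\end{aligned}\tag{16}$$

Put $h_\nu(t)=\Gamma(\nu+1)^{-1}\int_0^\infty y^\nu e^{-(t-y)^2/2}dy$. This is entire in $\nu$, and $h_\nu'=h_{\nu-1}$. Column operations with Hermite polynomials in the Hankel determinant give
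$$\Pi_0=\pm\prod_{i=0}^{n-1}\Gamma(M+i+1)\cdot\det\big[\partial_t^{i+j}h_{M+n-1}\big]_{0\le i,j<n}.\tag{17}$$
Divide by the gamma factors and continue to $\mu=0$. Then (14) and (16) hold with $\psi_0$ equal to the largest-eigenvalue distribution and $\Pi_0=T_k$, where
$$T_l=\det\big[\partial_t^{i+j}h_{m-1}\big]_{0\le i,j<m+l}.$$

**Step 2: the limit of $T_l$.** Consider (17) with size $m+l$, near $M=-l$. The Hankel entries with $i+j<l$ have at most simple poles, and the others are regular. Those with $i+j=l-1$ have residue $e^{-t^2/2}$. Comparing the poles of order $l$ gives
$$\tilde T_l:=e^{lt^2/4}T_l\ \propto\ e^{-lt^2/4}\int_{x_1<\dots<x_m<t}\prod_{i<j}(x_j-x_i)^2\prod_i(t-x_i)^le^{-x_i^2/2}\,dx_i .\tag{18}$$

Thus $\tilde T_0$, suitably normalised, tends to $F_2$. Also $\tilde T_1/\tilde T_0\propto e^{-t^2/4}Q(t)$, where $Q$ is the monic orthogonal polynomial of degree $m$ for $e^{-x^2/2}$ on $(-\infty,t)$.

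Let $\varphi_m$ and $K_m$ be the Hermite function and kernel. The orthogonality of $Q$ says that $e^{-x^2/4}Q(x)$ is a $t$-independent multiple of $(1-K_m1_{(t,\infty)})^{-1}\varphi_m$. By [TW1], $q(u)=\big((1-K_{\rm Ai}1_{(u,\infty)})^{-1}\operatorname{Ai}\big)(u)$. Hence the normalised $\tilde T_1$ tends to $qF_2$. Both limits are uniform in complex neighbourhoods of compact real intervals.

Induction in (4), using Cauchy's estimates in a sector around the positive axis, gives
$$\tau_l\sim c_l\,u^{-l^2/4}e^{-\frac23lu^{3/2}},\quad c_l>0,\qquad\frac{\tau_l^{(j)}}{\tau_l}=(-l\sqrt u)^j+o(u^{j/2}).\tag{19}$$
In particular, no $\tau_l$ vanishes identically.

Sylvester's identity $T_{l+1}T_{l-1}=T_l\,\partial_t^2T_l-(\partial_tT_l)^2$ becomes
$$\epsilon\,\tilde T_{l+1}\tilde T_{l-1}=\tilde T_l\,\partial_u^2\tilde T_l-(\partial_u\tilde T_l)^2-\tfrac12l\epsilon\,\tilde T_l^2 .$$
By induction, a constant multiple of $\tilde T_l$ converges to $\tau_l$ in the same sense. The maximum principle carries the convergence across any zeros of the divisor. So $\tau_l$ is analytic on $\mathbb R$.

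By (18) and Prékopa's theorem, $|\tilde T_l|$ is log-concave. Hence so is $|\tau_l|$. A nonzero analytic function with this property has no real zero, so $\tau_l>0$ by (19).

**Step 3: the limit of the equation.** With $(m)_j=m(m+1)\cdots(m+j-1)$, define the formal series
$$f=e^{tx-x^2/2}\sum_j\frac{\psi_j}{(m)_j}x^j,\qquad g=x^{-k}e^{kt^2/4}e^{x^2/2-tx}\sum_{j\le n}\frac{(n-j)!}{n!}\Pi_jx^j .$$
Only the first $\kappa+1$ coefficients of each series are used. Since $(m)_j\,n!/(n-\kappa+j)!$ does not depend on $j$, identity (14) is equivalent to
$$\operatorname*{Res}_{x=0}\ fg\,x^{-2}dx=0.\tag{20}$$
To the orders needed, (16) with $\mu=0$ is equivalent to
$$\begin{aligned}xf_{xx}+(m-tx+x^2)f_x+\kappa f_t&=0,\\xg_{xx}-(m-k-tx+x^2)g_x-k\Big(\frac{m+1}x-\frac t2\Big)g+g_t&=0.\end{aligned}$$
Substitute $x=\sqrt m/\rho$, with $\rho=1+\epsilon y$. The equations become
$$\begin{aligned}\kappa f_u+\rho(\rho^2f_y)_y+(u\rho-y^2)f_y&=0,\\g_u+\rho(\rho^2g_y)_y-(u\rho-y^2+k\epsilon\rho^2)g_y-k\big(y-\tfrac12\epsilon u+\epsilon^2\rho\big)g&=0.\end{aligned}\tag{21}$$

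Write $f=\sum_jf_jy^{-j}$ and $g=\sum_jg_jy^{k-j}$. Then $f_0=\psi_0$ and $g_0\propto\tilde T_k$. Since $x^{-2}dx$ is a constant multiple of $dy$, (20) says that $\sum_jf_jg_{\kappa-j}=0$.

Equations (21) determine $f_j$ and $g_j$ recursively, with divisors $\pm j+O(\epsilon^3)$. So $f_j$ and $g_j$ are obtained from $f_0$ and $g_0$ by differential operators that are polynomial in $u$ and regular at $\epsilon=0$. At $\epsilon=0$ the recursions are (5).

By [RRV], $f_0\to F$ as distributions. By Step 2, the normalised $g_0$ tends to $\tau_k$ with all derivatives. This proves (6) in the sense of distributions. Its leading coefficient is $(-\kappa)^\kappa\tau_k/\kappa!$, which never vanishes. So $F$ is analytic and (6) holds classically.

**Step 4: uniqueness.** By [RRV, Theorem 1.3], $1-F_\beta(x)=\exp\big(-\frac23\beta x^{3/2}(1+o(1))\big)$. With $v=\frac43u^{3/2}$, this says $1-F=e^{-(1+o(1))v}$. So $F$ satisfies the boundary condition.

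Give $u$ weight 2 and $\partial_u$ weight 1. The operators defining $f_j$ and $g_j$ have weight at most $j$. Their terms of weight exactly $j$ are found by deleting the last term of each recursion in (5) and treating $u$ as a constant.

By (19), equation (6), written in the variable $v$ and made monic, has coefficients that converge as $v\to\infty$. The limiting characteristic polynomial in $X$ is obtained from the top-weight terms by setting $u=1$, $\partial_u=2X$ on $F$, and $\partial_u=-k$ on $\tau_k$. The two generating series then solve first-order equations and equal
$$\Big(\frac{y-1}{y+1}\Big)^{\kappa X}\qquad\text{and}\qquad(y-1)^k .$$
Their product is a polynomial, and so has zero residue, when $\kappa X=0,-1,\dots,-k$. The characteristic roots are therefore $0,-1/\kappa,\dots,-1+1/\kappa$.

Let $\mathbf Y$ be the vector of $v$-derivatives of orders $0,\dots,\kappa-1$ of a nonzero solution $Y$. Diagonalising the limiting system and applying Gronwall's inequality gives
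$$|\mathbf Y(v)|\ge e^{-(1-1/\kappa+o(1))v}.$$
Since the coefficients are bounded, the standard interpolation inequality gives $|\mathbf Y(v)|\le C\sup_{[v,v+1]}|Y|$. So no nonzero solution is $O(e^{-cv})$ for every $c<1$. Applying this to the difference of two solutions proves uniqueness. ∎
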